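\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newcommand{\toba}{\mathfrak B}
\newcommand{\trid}{\triangleright}
\newcommand{\ku}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Sy}{\mathbb S}
\newcommand{\Al}{\mathbb A}
\newcommand{\sn}{\mathbb S_n}
\newcommand{\oper}{\#}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\car}{\operatorname{char}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lema}{Lemma}[section]
\newtheorem{theorem}[lema]{Theorem}
\newtheorem{prop}[lema]{Proposition}
\newtheorem{cor}[lema]{Corollary}
\theoremstyle{remark}
\newtheorem{obs}[lema]{Remark}

\begin{document}

\title[Nichols algebras over $\sn$]{On Nichols algebras of finite
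Gelfand--Kirillov dimension over the symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $n\ge 3$, all the finite-dimensional Yetter--Drinfeld
modules over $\ku\sn$ whose Nichols algebra has finite Gelfand--Kirillov
dimension. In particular, the Nichols algebras associated to the class of type
$(2,3)$ in $\Sy_5$ are infinite-dimensional. This was the last open case in the
classification of finite-dimensional complex pointed Hopf algebras over the
symmetric groups. We also obtain that the Fomin--Kirillov algebras
$\mathcal{FK}_n$, $n\ge 6$, have infinite Gelfand--Kirillov dimension.
\end{abstract}

\maketitle

\section*{Introduction}

This article is concerned with complex pointed Hopf algebras $H$ such that
$G(H)\simeq\sn$. By the Lifting Method \cite{AS}, their study begins with the
Nichols algebras of Yetter--Drinfeld modules over $\ku\sn$. The irreducible
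modules $M(\Oc_\pi,\rho)$ are indexed by a conjugacy class $\Oc_\pi$ and an
irreducible representation $\rho$ of the centralizer $\sn^\pi$. Andruskiewitsch
and Zhang \cite{AZ} proved that $\dim\toba(\Oc_\pi,\rho)=\infty$ when $\pi$ has
odd order, and when the cycles of even length in $\pi$ are precisely two
transpositions. Following an idea of Gra\~na \cite{G}, they looked for braided
subspaces of Cartan type. The subsequent progress is as follows.
\begin{itemize}
\item Reducible modules over $\sn$, $n\geq 3$, have infinite-dimensional Nichols
algebras \cite{AHS,HS}.
\item After \cite{AF,AFZ}, it was shown in \cite[Th. 1.1]{AFGV} that for
$n\ge5$ only three kinds of classes might support a finite-dimensional Nichols
algebra: the transpositions, the class of type $(2^3)$ in $\Sy_6$, and the class
of type $(2,3)$ in $\Sy_5$. As observed there, these are out of reach of
arguments with subracks.
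\item Recently, the transpositions for $n\ge6$, and hence the class $(2^3)$,
were discarded in \cite{AAHLRV} by semisimplification in characteristic $3$. It
follows that the Fomin--Kirillov algebra $\mathcal{FK}_n$ is
infinite-dimensional for $n\geq 6$; a different proof of this is in \cite{Z}.
\end{itemize}
Thus the class $(2,3)$ was left. Much less seems to be known about the
Gelfand--Kirillov dimension. Subspaces of affine Cartan type force it to be
infinite \cite{AAH}. But the criteria used for most classes in \cite{AFGV}, and
the proof in \cite{AAHLRV}, rest on results about finite-dimensional Nichols
algebras and give no estimate of the growth. For the related criterion of type C,
the extension to $\GK$ was proposed as a conjecture in \cite{A}.

\medbreak
We settle both questions, for all $n$, $\pi$ and $\rho$.

\begin{maintheorem}\label{main}
Let $n\ge3$, $\pi\in\sn$ and $\rho\in\widehat{\sn^\pi}$. Then
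$$\GK\toba(\Oc_\pi,\rho)=\infty,$$
with the following exceptions and no others.

(i) The six pairs in Table \ref{tabla}, whose Nichols algebras are
finite-dimensional.

(ii) The pairs with $\rho(\pi)=\id$ and either $\pi=e$, or $n=3$ and $\pi$ is a
$3$-cycle, or $n=4$ and $\pi$ has type $(2^2)$. Here $\toba(\Oc_\pi,\rho)$ is a
quantum polynomial algebra in $\dim M(\Oc_\pi,\rho)$ variables.
\end{maintheorem}

\begin{table}[ht]
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$n$ & {\bf Orbit} & {\bf Centralizer} & $\rho$ & $\dim\toba$ & {\bf Reference}\\
\hline
3 & $\Oc_2$ & $\Sy_2$ & $\sgn$ & 12 & \cite{FK,MS}\\ \hline
4 & $\Oc_2$ & $\Sy_2\times\Sy_2$ & $\sgn\otimes\varepsilon$, $\sgn\otimes\sgn$ & 576 & \cite{FK,MS}\\ \hline
4 & $\Oc_4$ & $\Z_4$ & $\pi\mapsto-1$ & 576 & \cite{AG}\\ \hline
5 & $\Oc_2$ & $\Sy_2\times\Sy_3$ & $\sgn\otimes\varepsilon$, $\sgn\otimes\sgn$ & 8294400 & \cite{FK,GG,V}\\ \hline
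\end{tabular}
\end{center}
\caption{The finite-dimensional Nichols algebras over $\sn$, $n\geq 3$}\label{tabla}
\end{table}

The proof is in \S\ref{proof}; the class $(2,3)$ is treated in Theorem
\ref{dostres}. From Theorem \ref{main} we deduce the answer for reducible
modules (Theorem \ref{reducible}) and the consequences for pointed Hopf algebras
(Corollary \ref{hopf}).

The two configurations of affine Cartan type found in \cite{AZ} turn out to
account for all the cases with $\rho(\pi)\neq\id$. However, one has to look for
them in higher degree, and for two classes also in characteristic $2$. For this
we use reduction modulo a prime and filtrations by normal subgroups, as in
\cite{HMV,AHV}, and the case $p=2$ of the functor introduced in \cite{AAHLRV}.
The case $\rho(\pi)=\id$ needs a different, combinatorial, argument. Our proofs
use neither the classifications of finite-dimensional Nichols algebras mentioned
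above nor a computer. The dimensions in Table \ref{tabla} are quoted from the
literature.

\section{Preliminaries and conventions}

We refer to \cite{AS} for Nichols algebras and to \cite{KL} for $\GK$. Groups
are finite, $\kk$ is an algebraically closed field, and $g\trid h=ghg^{-1}$.
We write $\varepsilon$ for the trivial character.

\subsection{Notation on the groups $\sn$}

Permutations are composed from right to left. The type of a permutation lists
the lengths of all its cycles, fixed points included; so type $(2^2,3)$ means
that $n=7$. The class of $j$-cycles in $\sn$ is $\Oc_j$ or $\Oc_j^n$. If
$\sigma\in\Sy_m$ and $\tau\in\Sy_{n-m}$, then $\sigma\oper\tau\in\sn$ is their
juxtaposition.

\begin{obs}\label{invert}
If $A\le\sn$ is abelian, then there is $t\in\sn$ with $t\trid a=a^{-1}$ for all
$a\in A$. Indeed, choose a point $p$ in each orbit of $A$ and set
$t(ap)=a^{-1}p$.
\end{obs}

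\subsection{Yetter--Drinfeld modules}

A Yetter--Drinfeld module over $\kk G$ is a $\kk G$-module
$V=\oplus_{g\in G}V_g$ with $hV_g=V_{h\trid g}$. It is assumed to be
finite-dimensional, except for graded Hopf algebras and for the infinitesimal
braidings in Corollary \ref{hopf}. Its support is $\{g:V_g\ne0\}$ and its
braiding is $c(v\otimes w)=gw\otimes v$, $v\in V_g$. Let $\theta_V$ be the
automorphism of $V$ that acts on $V_g$ as $g$. If $u\in U_r$, $w\in W_s$ and
$h=rs$, then
\begin{equation}\label{twist}
c^2(u\otimes w)=hr^{-1}u\otimes hs^{-1}w,\quad\text{that is}\quad
c^2=\theta_{U\otimes W}(\theta_U\otimes\theta_W)^{-1}.
\end{equation}
In particular, if $c^2=\id$ on $U\otimes W$, then $\supp U$ commutes with
$\supp W$.

Over $\ku$, Yetter--Drinfeld modules are completely reducible. The irreducible
module $V=M(\Oc_\pi,\rho)$ is induced from the representation $V_\pi=\rho$ of
the centralizer $G^\pi$, and $\theta_V$ is the scalar $\rho(\pi)$.

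If $X$ is a $G$-set with an equivariant map $\deg:X\to G$, then $\kk X$ denotes
the permutation module with basis $(v_x)_{x\in X}$, where $v_x$ has degree
$\deg x$. For $X\subset G$ we take $\deg x=x$. Finally, $F$ denotes the
Yetter--Drinfeld module $M(\Oc_2^3,\sgn)$ over $\kk\Sy_3$. If $\car\kk=2$, then
$F=\kk\Oc_2^3$.

\subsection{On Nichols algebras}

The component $\toba^j(V)$ is the quotient of $V^{\otimes j}$ by the kernel of
the quantum symmetrizer $S_j$. Put
$$\gamma_V(d)=\sum_{j\le d}\dim\toba^j(V),\qquad\text{so that}\qquad
\GK\toba(V)=\limsup_{d\to\infty}\frac{\log\gamma_V(d)}{\log d}.$$
Given braided vector spaces $U$ and $V$, possibly over different fields, we
write $U\preceq V$ if there is $C\in\N$ such that $\gamma_U(d)\le C\gamma_V(Cd)$
for all $d$. This relation is transitive and implies
$\GK\toba(U)\le\GK\toba(V)$. It holds if $U$ is a braided subspace of $V$.

\begin{obs}\label{modtwo}
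Let $\rho$ be a character of $G^\pi$ with values $\pm1$ and let $\car\kk=2$. Then
$\kk\Oc_\pi\preceq M(\Oc_\pi,\rho)$. Indeed, $G$ acts on the complex module
$M(\Oc_\pi,\rho)$ by signed permutation matrices. So its symmetrizers are integer
matrices, which reduce modulo $2$ to those of $\kk\Oc_\pi$; and reduction does
not increase the rank.
\end{obs}

\begin{lema}\label{primitive}
Let $R=\oplus_{j\geq 0} R^j$ be a connected graded Hopf algebra in the category
of Yetter--Drinfeld modules over $\kk G$, and let
$U\subset R^1\oplus\dots\oplus R^m$ be a submodule of primitive elements. Then
$\gamma_U(d)\le\sum_{j\le md}\dim R^j$.
\end{lema}

\begin{proof}
Let $\Delta^{(j)}:R\to R^{\otimes j}$ be the iterated coproduct and $\epsilon$
the counit. The map $(\id-\epsilon)^{\otimes j}\Delta^{(j)}$ kills products of
fewer than $j$ elements of $U$, and sends $u_1\cdots u_j$ to
$S_j(u_1\otimes\dots\otimes u_j)$. Hence the multiplication $T(U)\to R$ is
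injective on any graded complement of $\oplus_j\ker S_j$.
\end{proof}

The next result is known in characteristic $0$ \cite{AAH}. We need it also in
characteristic $2$, where the same argument works.

\begin{prop}\label{affine}
Let $V$ have a basis $v_1,\dots,v_\ell$ with
$c(v_i\otimes v_j)=q_{ij}v_j\otimes v_i$. Assume that either

(a) $\ell=2$, $q_{11}=q_{22}=\kappa$ and $q_{12}q_{21}=\kappa^{-2}\ne1$; or

(b) $\ell=3$, $q_{ii}=-1\neq1$ and $q_{ij}q_{ji}=-1$ for all $i\ne j$.

\noindent Then $\gamma_V(3k^2)\ge2^k$ for all $k$; hence $\GK\toba(V)=\infty$.
\end{prop}

\begin{proof}
We recall two facts that hold over any field, see \cite{Kh,H,AHS,HS} and the
account in \cite[\S3]{WH}. First, $\toba(V)\simeq\otimes_l\toba(W_l)$ as
$\N_0^\ell$-graded spaces, for some family of one-dimensional graded objects
$W_l$. Their degrees and the opposites of these form the set of roots $\Delta^V$.
Second, suppose that the numbers
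$$-a_{ij}=\min\{m\ge0:(1+q_{ii}+\dots+q_{ii}^m)(q_{ii}^mq_{ij}q_{ji}-1)=0\},
\qquad j\ne i,$$
are finite, and put $a_{ii}=2$. Then there is a braided vector space $R_iV$ of
diagonal type with $\Delta^{R_iV}=s_i(\Delta^V)$, where
$s_i(\alpha_j)=\alpha_j-a_{ij}\alpha_i$. If $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$ for
all $j\ne i$, then $R_iV$ has the same scalars $q_{jj}$ and $q_{jk}q_{kj}$ as
$V$.

In our situation the last condition holds, and $(a_{ij})$ is of type
$A^{(1)}_{\ell-1}$. So all the iterated reflections of $V$ satisfy the same
hypothesis as $V$, and $\Delta^V$ contains the real roots of
$A^{(1)}_{\ell-1}$. Among them are $\alpha_1+i(\alpha_1+\dots+\alpha_\ell)$,
$0\le i<k$, whose heights add up to at most $3k^2$. Each subset of these roots
contributes to $\gamma_V(3k^2)$.
\end{proof}

\section{On the growth of Nichols algebras}

In this section $G$ is any finite group and $U$, $V$, $W$ are Yetter--Drinfeld
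modules over $\kk G$.

\subsection{Braided commutators}

We put $[U,W]=(\id-c^2)(U\otimes W)$, a Yetter--Drinfeld submodule of
$U\otimes W$. The following lemma is a variant of the subquotients of fixed slope
used in \cite{AAH} for diagonal braidings.

\begin{lema}\label{commutator}
$[U,W]\preceq U\oplus W$.
\end{lema}

\begin{proof}
Grade $B=\toba(U\oplus W)$ by $\N_0^2$, with $U$ in degree $(1,0)$ and $W$ in
degree $(0,1)$. For $\xi\in U\otimes W$, let $z\in B^{(1,1)}$ be the image of
$\xi-c\xi$. Then
$$\Delta(z)=z\otimes1+1\otimes z+\zeta,\qquad \zeta=(\id-c^2)\xi\in U\otimes W.$$
These elements $z$ form a submodule $L$, and $z\mapsto\zeta$ is an isomorphism
$L\simeq[U,W]$ because $B^2$ has no non-zero primitive elements. In the braided
tensor power $B^{\otimes d}$ we have
$$\Delta^{(d)}(z)=\sum_iz^{(i)}+\sum_{i<j}\zeta^{(i,j)},$$
where the superscripts indicate the positions. Give
$B^{(a_1,b_1)}\otimes\dots\otimes B^{(a_d,b_d)}$ the weight $\sum_ii(b_i-a_i)$.
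This is an algebra grading in which $z^{(i)}$ has weight $0$ and $\zeta^{(i,j)}$
has weight $j-i>0$. Since $(B^{(1,1)})^{\otimes d}$ has weight $0$, the terms
$\zeta^{(i,j)}$ do not contribute to the component of
$\Delta^{(d)}(z_1\cdots z_d)$ in this space, for $z_1,\dots,z_d\in L$. So that
component is $S_d(z_1\otimes\dots\otimes z_d)$, with $S_d$ the symmetrizer of
$L$. Hence $\dim B^{2d}\ge\dim\toba^d(L)$.
\end{proof}

We can now carry over to degree two the argument of \cite{AZ} with a pair of
mutually inverse elements.

\begin{prop}\label{criterion}
Assume that $\theta_U\otimes\theta_W=\id$. Let $h\in G$ and $\kappa\ne\pm1$ be
such that $\kappa$ is an eigenvalue of $h$ on $(U\otimes W)_h$, and also of
$h^{-1}$ on $(U\otimes W)_{h^{-1}}$. Then $\GK\toba(U\oplus W)=\infty$.
\end{prop}

\begin{proof}
Let $u_1$, $u_2$ be corresponding eigenvectors. They are linearly independent,
since $\kappa^2\ne1$ forces $h\ne h^{-1}$. By \eqref{twist}, $c^2u_i=\kappa u_i$,
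so $u_i\in[U,W]$. They span a braided subspace with $q_{11}=q_{22}=\kappa$ and
$q_{12}=q_{21}=\kappa^{-1}$. Apply Proposition \ref{affine} (a) and Lemma
\ref{commutator}.
\end{proof}

\begin{cor}\label{double}
If $\car\kk\ne3$, then $\GK\toba(F\oplus F)=\infty$.
\end{cor}

\begin{proof}
We have $\theta_F=-\id$. If $h\in\Sy_3$ is either $3$-cycle, then
$(F\otimes F)_h$ is the sum of three lines permuted cyclically by $h$. So we may
take as $\kappa$ a primitive cube root of $1$.
\end{proof}

\subsection{Two reduction arguments}

The first one applies the functor of \cite[\S2]{AAHLRV} with $p=2$. In this case
the functor is Tate cohomology, and we describe it directly.

\begin{lema}\label{fold}
Let $\car\kk=2$, let $X$ be a conjugacy class of $G$, and let $g\in G$ be an
involution with centralizer $C$. Consider the $C$-set
$$Y=\big\{\{x,y\}\subset X:\ y=g\trid x\ne x,\ xy=yx\big\},\qquad\deg\{x,y\}=xy.$$
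Then the Yetter--Drinfeld module $\kk(X\cap C)\oplus\kk Y$ over $\kk C$ satisfies
$$\kk(X\cap C)\oplus\kk Y\preceq\kk X.$$
\end{lema}

\begin{proof}
For a $\kk\langle g\rangle$-module $M$, let
$\overline M=\ker(1+g)/\operatorname{im}(1+g)$. The natural map
\begin{equation}\label{kunneth}
\overline M\otimes\overline{M'}\to\overline{M\otimes M'},\qquad
[m]\otimes[m']\mapsto[m\otimes m'],
\end{equation}
is bijective. Indeed, the only indecomposable modules are the trivial and the
regular one, and $\overline M=0$ for free $M$. If $M$ is a Yetter--Drinfeld
module over $\kk G$, then $\oplus_{h\notin C}M_h$ is free over
$\kk\langle g\rangle$. Hence $\overline M=\oplus_{h\in C}\overline{M_h}$ is a
Yetter--Drinfeld module over $\kk C$. Taking representatives of degree in $C$, we
see that \eqref{kunneth} preserves the gradings, the actions and the braidings.
So $M\mapsto\overline M$ is a braided monoidal functor. Therefore
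$R=\overline{\toba(\kk X)}$ is a connected graded Hopf algebra over $\kk C$ as in
Lemma \ref{primitive}, and $\dim R^j\le\dim\toba^j(\kk X)$.

Clearly $R^1=\kk(X\cap C)$, and its elements are primitive. Next, $G$ and $c$
preserve the partition of $X\times X$ into commuting and non-commuting pairs. If
$x$ and $y$ commute, then $c(v_x\otimes v_y)=v_y\otimes v_x$. Thus the products
$v_xv_y=v_yv_x$, indexed by the unordered pairs of distinct commuting elements,
are a basis of a direct summand of the $G$-module
$\toba^2(\kk X)\simeq\operatorname{im}(\id+c)$, and $G$ permutes them. Those
indexed by $Y$ are fixed by $g$. So their classes are linearly independent in
$R^2$ and span a copy of $\kk Y$. For $\{x,y\}\in Y$,
$$\Delta(v_xv_y)=v_xv_y\otimes1+1\otimes v_xv_y+(1+g)(v_x\otimes v_y),$$
hence $[v_xv_y]$ is primitive in $R$. Now apply Lemma \ref{primitive}.
\end{proof}

The idea of the second argument comes from \cite{HMV,AHV}.

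\begin{lema}\label{filtration}
Let $N$ be an abelian normal subgroup of $G$ and $J$ the augmentation ideal of
$\kk N$. Regard $V/JV$ and $\kk\otimes_\Z N$ as Yetter--Drinfeld modules over
$\kk(G/N)$, the latter in degree $e$ with the action by conjugation. Then
$$V/JV\oplus(\kk\otimes_\Z N)\preceq V.$$
\end{lema}

\begin{proof}
Let $I$ be the kernel of the Hopf algebra map
$A=\toba(V)\#\kk G\to\kk(G/N)$. Then $\oplus_jI^j/I^{j+1}$ is a graded Hopf
algebra with $\kk(G/N)$ in degree $0$. So it has the form $R\#\kk(G/N)$, with $R$
a connected graded Hopf algebra as in Lemma \ref{primitive}. Since
$\toba^j(V)\subset I^j$, we have
$$|G/N|\sum_{j\le d}\dim R^j=\dim A/I^{d+1}\le|G|\,\gamma_V(d).$$
The ideal $I$ is homogeneous for the grading of $A$ given by $\toba(V)$. For
$x\in N$ and $v\in V$ we have $(x-1)v=(x\cdot v-v)x+v(x-1)$ in $A$. It follows
that the components of $I^2$ of degrees $0$ and $1$ are $J^2\kk G$ and
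$JV\otimes\kk G+V\otimes J\kk G$. Hence $J/J^2\oplus V/JV$ embeds in $I/I^2$.
The formulas
$$\Delta(x-1)=(x-1)\otimes1+x\otimes(x-1),\qquad
\Delta(v)=v\otimes1+h\otimes v\quad(v\in V_h)$$
show that its image lies in $R^1$ and has the stated $G/N$-grading. Finally,
$J/J^2\simeq\kk\otimes_\Z N$ and the elements of $R^1$ are primitive, so Lemma
\ref{primitive} applies.
\end{proof}

\subsection{Vectors with trivial self-braiding}

In characteristic $0$, a non-zero vector $v$ with $c(v\otimes v)=v\otimes v$
generates a polynomial algebra. Two such vectors with non-commuting degrees
generate much more.

\begin{prop}\label{one}
Let $\car\kk=0$. Assume that there are $x,y\in G$ with $xy\ne yx$, and non-zero
$v\in V_x$, $w\in V_y$ with $xv=v$, $yw=w$. Then $\GK\toba(V)=\infty$.
\end{prop}

\begin{proof}
Put $(x_i,v_i)=(x,v)$ for $i$ odd and $(x_i,v_i)=(y,w)$ for $i$ even. Choose
$f_i\in V^*$ with $f_i(v_i)=1$ and $f_i(V_g)=0$ for $g\ne x_i$. The coproduct
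gives skew derivations $\partial_i$ of $\toba(V)$ such that
$$\partial_i(u_1\cdots u_l)=\sum_jf_i(u_j)\,u_1\cdots u_{j-1}(x_iu_{j+1})\cdots(x_iu_l),
\qquad u_j\in V.$$
A \emph{word} is a product of $G$-homogeneous non-zero vectors of $V$, called its
letters; a \emph{block} is a power of a letter. Suppose that a word $\omega$ has
exactly $m$ letters of degree $x_i$, all equal to $v_i$. Since $x_iv_i=v_i$,
\begin{equation}\label{delete}
\partial_i^{m}\omega=m!\,\omega',\qquad\partial_i^{m+1}\omega=0.
\end{equation}
Here $\omega'$ is obtained by deleting these $m$ letters and replacing any other
letter $u$ by $x_i^ju$, where $j$ is the number of deleted letters to the left of
$u$.

Fix $k\in\N$ and $a=(a_1,\dots,a_k)$ with all $a_i\ge2^k$. We construct words
$\omega_0=1,\omega_1,\dots,\omega_k$ such that $\omega_i$ has $a_1+\dots+a_i$
letters, none of degree $x_{i+1}$, is a product of at most $2^i-1$ blocks, and
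satisfies, for $i\geq 1$,
\begin{equation}\label{step}
\partial_i^{a_i}\omega_i=a_i!\,\omega_{i-1},\qquad\partial_i^{a_i+1}\omega_i=0.
\end{equation}
Let $\omega_{i-1}=u_1^{m_1}\cdots u_p^{m_p}$, $p<2^{i-1}$. Choose
$e_1,\dots,e_p\in\{0,1\}$ one after the other so that, with $j_l=e_1+\dots+e_l$,
the degree of $\tilde u_l=x_i^{-j_l}u_l$ is not $x_{i+1}$. This is possible: if
the choice $e_l=0$ gives the degree $x_{i+1}$, then $e_l=1$ gives
$x_i^{-1}\trid x_{i+1}\ne x_{i+1}$. Set
$$\omega_i=v_i^{e_1}\tilde u_1^{m_1}\cdots v_i^{e_p}\tilde u_p^{m_p}\,v_i^{a_i-j_p},$$
where $j_0=0$. This word has at most $2p+1$ blocks and no letter of degree
$x_{i+1}$. No $\tilde u_l$ has degree $x_i$, because no $u_l$ has. So
\eqref{step} follows from \eqref{delete}.

Write $\omega(a)=\omega_k$ and $D_b=\partial_1^{b_1}\cdots\partial_k^{b_k}$. By
\eqref{step}, $D_a\omega(a)=a_1!\cdots a_k!\ne0$. Also $D_b\omega(a)=0$ whenever
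$b\neq a$ and $b_i>a_i$ for the largest $i$ with $b_i\ne a_i$. Hence the
$\omega(a)$ are linearly independent, and $\gamma_V(kd)\ge(d-2^k)^k$ for
$d\geq 2^k$. Thus $\GK\toba(V)\ge k$ for every $k$.
\end{proof}

\section{On Nichols algebras over $\sn$}

From now on Yetter--Drinfeld modules are complex, except in the proofs of
Theorems \ref{dostres} and \ref{transp}. There $\kk$ has characteristic $2$, and
$P$ denotes the permutation module of $\Sy_3$ with basis $p_1,p_2,p_3$, placed in
degree $e$.

\subsection{Nichols algebras of the orbit of type $(2,3)$}

\begin{theorem}\label{dostres}
Let $\pi=(12)(345)\in\Sy_5$ and let $\rho$ be the character of
$\Sy_5^\pi=\langle\pi\rangle$ with $\rho(\pi)=-1$. Then
$\GK\toba(\Oc_\pi,\rho)=\infty$.
\end{theorem}

\begin{proof}
By Remark \ref{modtwo} it suffices to consider $\kk X$, where $X=\Oc_\pi$. We
apply Lemma \ref{fold} to $g=(12)$. Here
$C=\langle g\rangle\times\Sy_{\{3,4,5\}}$ and $X\cap C=\{\pi,\pi^{-1}\}$. The
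involution $g$ inverts each of
$$(45)(123),\qquad(35)(124),\qquad(34)(125).$$
So the three corresponding pairs $\{x,x^{-1}\}$ belong to $Y$. They have degree
$e$, and $C$ permutes them as it permutes $3,4,5$. That is, they span a copy of
$P$, on which $C$ acts through $\Sy_{\{3,4,5\}}$. With $U=\kk\{\pi,\pi^{-1}\}$ we
get $U\oplus P\preceq\kk X$.

Now $\theta_U=\id$ and $\theta_P=\id$. For $h=\pi^{\pm1}$ we have
$(U\otimes P)_h=v_h\otimes P$, and $h$ permutes the three basis vectors of this
space cyclically. Hence Proposition \ref{criterion} applies, with $\kappa$ a
primitive cube root of $1$ in $\kk$.
\end{proof}

\subsection{Nichols algebras of orbits of involutions}

The infinite dimension in the following theorem is due to \cite{AFZ} for
$\deg\rho>1$ and to \cite{AAHLRV} for $\deg\rho=1$.

\begin{theorem}\label{transp}
Let $\pi=(12)\in\sn$ and $\rho\in\widehat{\sn^\pi}$ with $\rho(\pi)=-\id$. If
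$\deg\rho>1$ or $n\ge6$, then $\GK\toba(\Oc_2^n,\rho)=\infty$.
\end{theorem}

\begin{proof}
The sum of the components of $M(\Oc_2^n,\rho)$ of degrees $(12)$, $(13)$, $(23)$
is a Yetter--Drinfeld module over $\ku\Sy_3$, isomorphic to $\deg\rho$ copies of
$F$. So Corollary \ref{double} settles the case $\deg\rho>1$.

Let $\deg\rho=1$ and $n\geq 6$. Then $\rho$ has values $\pm1$. By Remark
\ref{modtwo} it suffices to consider $\kk\Oc_2^n$, and then its braided subspace
$\kk X$, where $X=\Oc_2^6$. We apply Lemma \ref{fold} to $g=(12)(34)(56)$. Here
$C=N\rtimes\Sy_3$, where $N=\langle(12),(34),(56)\rangle$ and $\Sy_3$ permutes
the three sets $\{1,2\}$, $\{3,4\}$, $\{5,6\}$. We have
$X\cap C=\{(12),(34),(56)\}$. The other twelve transpositions form the six
elements of $Y$, two for each pair of these sets; for instance $\{(13),(24)\}$
and $\{(14),(23)\}$.

Next we apply Lemma \ref{filtration} to $V=\kk(X\cap C)\oplus\kk Y$ and $N$. The
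elements of $X\cap C$ lie in $N$ and are fixed by $N$; they give a copy of $P$ in
$V/JV$. The two elements of $Y$ attached to a pair of sets form an $N$-orbit, and
the image of their degrees in $C/N=\Sy_3$ is the transposition of that pair. They
give a copy of $F$ in $V/JV$. Lastly $\kk\otimes_\Z N\simeq P$. Therefore
$$F\oplus P\oplus P\preceq\kk X.$$
By \eqref{twist}, $c^2(v_t\otimes p)=v_t\otimes tp$ for $t\in\Oc_2^3$ and
$p\in P$. So $[F,P]$ has the basis $v_{(ij)}\otimes(p_i+p_j)$, and
$[F,P]\simeq F$. By Lemma \ref{commutator},
$$F\oplus F\simeq[F,P\oplus P]\preceq F\oplus P\oplus P\preceq \kk X.$$
We conclude by Corollary \ref{double}.
\end{proof}

\begin{obs}
For $n\ge6$, the Fomin--Kirillov algebra $\mathcal{FK}_n$ projects onto one of the
Nichols algebras in Theorem \ref{transp}. Hence $\GK\mathcal{FK}_n=\infty$. More
precisely, the proof and Proposition \ref{affine} give $b>0$ such that
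$\sum_{j\le d}\dim\mathcal{FK}_n^j\ge2^{b\sqrt d}$ for all large $d$.
\end{obs}

The next lemma contains the configuration found in \cite{AZ} for the type
$(2^2)$, together with a form of the reduction argument in the same paper.

\begin{lema}\label{restrict}
Let $\pi=\sigma\oper\tau$ with $\sigma$ of type $(2^2)$ or $(2^3)$, and let
$V=M(\Oc_\pi,\rho)$ with $\rho(\pi)=-\id$. If $e\oper\tau$ fixes a non-zero
vector of $V_\pi$, then $\GK\toba(V)=\infty$.
\end{lema}

\begin{proof}
Let $W$ be the space of vectors fixed by $e\oper\tau$ in
$\oplus_{x\in\Oc_\sigma}V_{x\oper\tau}$. It is a braided subspace of $V$. Its
braiding is that of a Yetter--Drinfeld module over $\ku\Sy_4$ or $\ku\Sy_6$, with
support $\Oc_\sigma$ and $\theta_W=-\id$.

If $\sigma$ has type $(2^3)$, an outer automorphism of $\Sy_6$ carries
$\Oc_\sigma$ to $\Oc_2^6$, and Theorem \ref{transp} applies to any irreducible
summand of $W$.

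If $\sigma$ has type $(2^2)$, write $\Oc_\sigma=\{x,y,z\}$. For $t\in\Oc_\sigma$,
let $\chi_t$ be the character of the group $\{e,x,y,z\}$ with kernel $\{e,t\}$.
Only $\chi_y$ and $\chi_z$ can occur in $W_x$. Both do, because some element of
the centralizer of $x$ exchanges $y$ and $z$. The same holds for the other two
components. Choose non-zero $w_1\in W_x$, $w_2\in W_y$, $w_3\in W_z$ affording
$\chi_y$, $\chi_z$, $\chi_x$ respectively. Then $q_{ii}=-1$ and
$q_{12}q_{21}=\chi_z(x)\chi_y(y)=-1$; by cyclic symmetry
$q_{23}q_{32}=q_{31}q_{13}=-1$. Apply Proposition \ref{affine} (b).
\end{proof}

\begin{prop}\label{involutions}
Let $\pi\in\sn$ be an involution that is not a transposition, and let
$\rho(\pi)=-\id$. Then $\GK\toba(\Oc_\pi,\rho)=\infty$.
\end{prop}

\begin{proof}
Write $\pi=t_1\cdots t_m$ as a product of $m\ge2$ disjoint transpositions, and
let $v$ be a common eigenvector of the $\rho(t_i)$. The product of the
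eigenvalues is $-1$. If $t_i$ and $t_j$ have opposite eigenvalues, then the
product of the remaining transpositions fixes $v$. Otherwise all the eigenvalues
are $-1$, so $m\geq 3$ is odd and $t_4\cdots t_m$ fixes $v$. In both cases Lemma
\ref{restrict} applies, after renumbering the points.
\end{proof}

\subsection{Nichols algebras of orbits of type D}

A conjugacy class is \emph{of type D} \cite{AFGV} if it contains $r$, $s$ that are
not conjugate in $\langle r,s\rangle$ and satisfy
\begin{equation}\label{square}
(rs)^2\ne(sr)^2;\quad\text{equivalently, $(rs)^2$ does not commute with $r$.}
\end{equation}
Such a class only supports infinite-dimensional Nichols algebras
\cite{HS,AFGV}. Over $\sn$ more is true.

\begin{prop}\label{typeD}
If $\Oc_\pi\subset\sn$ is of type D and $\rho(\pi)=-\id$, then
$\GK\toba(\Oc_\pi,\rho)=\infty$.
\end{prop}

\begin{proof}
Let $V=M(\Oc_\pi,\rho)$, let $r$, $s$ be as above, and let $R\ne S$ be their
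classes in $K=\langle r,s\rangle$. If $R^{-1}\ne S$, replace $R$ by
$R\cup R^{-1}$ and $S$ by $S\cup S^{-1}$. In either case $R$ and $S$ are disjoint
subsets of $\Oc_\pi$, and one of $r^{-1}$, $s^{-1}$ is in $R$ and the other in
$S$. So $U=\oplus_{x\in R}V_x$ and $W=\oplus_{x\in S}V_x$ are Yetter--Drinfeld
modules over $\ku K$, and $U\oplus W$ is a braided subspace of $V$.

Let $h=rs$ and let $m$ be the least positive integer such that $z=h^m$ commutes
with $r$. Then $z$ commutes with $s$, and $m\ge3$ by \eqref{square}. The sum of
the spaces $h^i(V_r\otimes V_s)$, $0\le i<m$, is direct. So it is the
$\langle h\rangle$-module induced from the $\langle z\rangle$-module
$V_r\otimes V_s$. Let $\mu$ be an eigenvalue of $z$ on $V_r\otimes V_s$. Then
every $m$-th root of $\mu$ is an eigenvalue of $h$ on $(U\otimes W)_h$. As
$m\geq 3$, one of these roots, say $\kappa$, is not $\pm1$.

By Remark \ref{invert} some $t\in\sn$ inverts both $r$ and $z$. Hence $z^{-1}$
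has the same eigenvalues on $V_{r^{-1}}=tV_r$ as $z$ has on $V_r$. The same goes
for $s$. So $\mu$ is an eigenvalue of $z^{-1}$ on $V_{s^{-1}}\otimes V_{r^{-1}}$.
This space lies in $(U\otimes W)_{h^{-1}}$ or in $(W\otimes U)_{h^{-1}}$, and
these are isomorphic through the braiding. Inducing as before, we see that
$\kappa$ is an eigenvalue of $h^{-1}$ on $(U\otimes W)_{h^{-1}}$. Now apply
Proposition \ref{criterion}.
\end{proof}

The classes of type D in $\sn$ were studied in \cite[\S4]{AFGV}. For completeness
we prove the part of those results that we need.

\begin{lema}\label{list}
Let $\pi\in\sn$ have even order greater than $2$. If its type is not $(4)$,
$(2,3)$ or $(2^2,3)$, then $\Oc_\pi$ is of type D.
\end{lema}

\begin{proof}
If $\Oc_\sigma$ is of type D, or contains a pair satisfying \eqref{square}, then
the same is true of $\Oc_{\sigma\oper\tau}$: take $r\oper\tau$ and $s\oper\tau$.

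\emph{Step 1. The types $(1,4)$, $(2,4)$ and $(8)$ are of type D.} In each row
below, $r$ normalizes $N$, $r^2\notin N$, and $rs\in N$ has odd order and does
not commute with $r$. So \eqref{square} holds, and $r$, $s$ have different images
in the abelian group $\langle r\rangle N/N$.
$$\begin{array}{|c|c|c|c|}
\hline r&s&rs&N\\ \hline
(2354)&(1435)&(12345)&\langle(12345)\rangle\\
(14)(2536)&(25)(1634)&(123)&\langle(123),(456)\rangle\\
(12345678)&(14387652)&(153)&\Al_{\{1,3,5,7\}}\times\Al_{\{2,4,6,8\}}\\ \hline
\end{array}$$

\emph{Step 2. The type $(j)$ is of type D for all $j\ge5$.} Let
$r=(12\dots j)$, whose centralizer is $\langle r\rangle$. Suppose that $j$ is odd
and let $t=(12)$. Take $s=tr^{-1}t$ if $j=5$ and $s=trt$ if $j\ge7$. Then $r$ and
$s$ are not conjugate in $\Al_j$. For $j=5$, $rs$ is a $3$-cycle. For $j\ge7$,
$(rs)^2$ fixes $2$ and sends $1$ to $6$. In both cases
$(rs)^2\notin\langle r\rangle$.

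Suppose that $j\ne8$ is even, and identify the points with $\Z/j$. Let $s(i)=i+1$
for $i$ even and $s(i)=i-3$ for $i$ odd. Then $s^2(i)=i-2$, so $s$ is a
$j$-cycle. On the centralizer of $r^2$, which contains $r$ and $s$, the map
$f\mapsto f(0)+f(1)-1$ is a homomorphism to $\Z/j$. It takes the different values
$2$ and $-2$ at $r$ and $s$. Finally, $(rs)^2$ adds $4$ to the even points and
$-4$ to the odd ones. So it is not in $\langle r\rangle$, as $j\nmid8$.

\emph{Step 3. If $\sigma$ has type $(1,2)$, $(2^3)$, $(2,3)$ or $(4)$, and $\tau$
is a cycle of length at least $3$, then $\Oc_{\sigma\oper\tau}$ is of type D.}
The following pairs $a,b\in\Oc_\sigma$ satisfy \eqref{square}, their products
having orders $3$, $3$, $5$ and $3$:
\begin{align*}
&(12),\ (23);&&(12)(34)(56),\ (16)(23)(45);\\
&(12)(345),\ (13)(245);&&(1234),\ (1243).
\end{align*}
Take $r=a\oper\tau$ and $s=b\oper\tau^{-1}$, which have different projections to
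$\langle\tau\rangle$.

Now let $\pi$ be as in the statement. By Step 2 we may assume that its cycles
have length at most $4$. If it has a $4$-cycle, then it has some other cycle, and
Step 1 or Step 3 applies. Otherwise it has a $2$-cycle and a $3$-cycle. After
removing a $3$-cycle, the remaining type is neither $(2)$ nor $(2^2)$. So it
contains $(1,2)$, $(2^3)$ or $(2,3)$, and Step 3 applies.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proof}

Let $V=M(\Oc_\pi,\rho)$ and $\rho(\pi)=q\id$.

\emph{Case $q\ne\pm1$.} Then $\pi\neq\pi^{-1}$. As in \cite{AZ}, non-zero vectors
in $V_\pi$ and $V_{\pi^{-1}}$ span a braided subspace with $q_{11}=q_{22}=q$ and
$q_{12}=q_{21}=q^{-1}$. So $\GK\toba(V)=\infty$ by Proposition \ref{affine} (a).

\emph{Case $q=1$.} By Proposition \ref{one}, $\GK\toba(V)=\infty$ unless the
elements of $\Oc_\pi$ commute with each other. If they do, they generate an
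abelian normal subgroup of $\sn$, and we are in the situation (ii). Then $V$ is
of diagonal type with $q_{ii}=1$, and we claim that $c^2=\id$. This is clear if
$\pi=e$ or $n=3$, since the support acts trivially. If $n=4$ and
$\Oc_\pi=\{\pi,y,z\}$, then $\rho$ factors through the abelian group
$\Sy_4^\pi/\langle\pi\rangle$, so it is a character, and $\rho(y)=\rho(z)=\pm1$.
Hence each element of $\Oc_\pi$ acts by this same sign on the two components of
degree different from itself, and the claim follows. Thus $\toba(V)$ is a quantum
polynomial algebra.

\emph{Case $q=-1$.} Then $\pi$ has even order. If $\pi$ is an involution, Theorem
\ref{transp} and Proposition \ref{involutions} leave only the transpositions with
$n\le5$ and $\deg\rho=1$, which are in Table \ref{tabla}. Otherwise, Lemma
\ref{list} and Proposition \ref{typeD} leave the types $(4)$, $(2,3)$ and
$(2^2,3)$. The first is in Table \ref{tabla}, and the second is covered by
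Theorem \ref{dostres}. In the third, the $3$-cycle of $\pi$ equals $\pi^4$ and so
acts trivially on $V_\pi$; hence Lemma \ref{restrict} applies. \qed

\subsection{Reducible modules and pointed Hopf algebras}

Let $\ku^d$ denote the trivial $\sn$-module of dimension $d$, placed in degree
$e$.

\begin{theorem}\label{reducible}
Let $n\ge3$ and let $V$ be a finite-dimensional Yetter--Drinfeld module over
$\ku\sn$. Then $\GK\toba(V)<\infty$ if and only if either

(a) $c^2=\id$ on $V\otimes V$, or

(b) $V\simeq M\oplus\ku^d$, with $M$ in Table \ref{tabla} and $d\ge0$.

\noindent For $n\ge5$, (a) means that $V=V_e$. Moreover, $\dim\toba(V)<\infty$ if
and only if $V=0$ or $V$ is in Table \ref{tabla}.
\end{theorem}

\begin{proof}
In case (a) the support of $V$ is commutative, so $V$ is of diagonal type with
$q_{ij}q_{ji}=1$, and $\toba(V)$ is a quotient of a quantum polynomial algebra.
For $n\geq5$ the only commutative conjugacy class is $\{e\}$. In case (b),
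$\toba(V)\simeq\toba(M)\otimes\ku[x_1,\dots,x_d]$. So $\GK\toba(V)<\infty$ in
both cases.

For the converse, observe that $\rho(\pi)=\sgn(\pi)\id$ for all the exceptions in
Theorem \ref{main}. Therefore
\begin{equation}\label{sign}
\GK\toba(Z)<\infty\implies h\text{ acts on $Z_h$ by }\sgn(h)\text{ for all }h\in\sn,
\end{equation}
for any Yetter--Drinfeld module $Z$ over $\ku\sn$. Assume that
$\GK\toba(V)<\infty$ and write $V=\oplus_iV_i$ with $V_i$ irreducible. Let
$i\ne j$. By \eqref{twist} and \eqref{sign}, $c^2$ acts on $(V_i\otimes V_j)_h$
as $\sgn(h)h$; in particular it is diagonalizable. By Lemma \ref{commutator},
\eqref{sign} also applies to $Z=[V_i,V_j]$. So $c^2$ is the identity on the image
of $\id-c^2$. Hence $c^2=\id$ on $V_i\otimes V_j$.

If all the $V_i$ are as in Theorem \ref{main} (ii), this gives (a). Otherwise
some summand, say $V_1$, is in Table \ref{tabla}, and its support generates
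$\sn$. For $j\ne1$, the support of $V_j$ commutes with that of $V_1$, so it is
$\{e\}$. Then \eqref{twist} shows that $\supp V_1$ acts trivially on $V_j$, and we
get (b). The last assertion follows, because a summand as in Theorem \ref{main}
(ii) generates an infinite-dimensional subalgebra.
\end{proof}

Finite-dimensional complex pointed Hopf algebras over $\sn$ were classified for
$n=3$ in \cite{AHS}, for $n=4$ in \cite{GG}, and for $n\ge6$ in \cite{AAHLRV}.
Part (1) below supplies the missing value of $n$, and part (2) extends
\cite[Th. 1.3]{AAHLRV}.

\begin{cor}\label{hopf}
Let $H$ be a complex pointed Hopf algebra with $G(H)\simeq\sn$.

(1) If $n=5$ and $\dim H<\infty$, then either $H\simeq\ku\Sy_5$, or the
infinitesimal braiding of $H$ is $M(\Oc_2,\sgn\otimes\varepsilon)$ or
$M(\Oc_2,\sgn\otimes\sgn)$. In the latter cases $H$ is one of the Hopf algebras
described in \cite{GG}.

(2) If $n\ge6$ and $\GK H<\infty$, then $H$ is a smash product $K\#\ku\sn$, where
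$K$ is a connected Hopf subalgebra.
\end{cor}

\begin{proof}
Let $V$ be the infinitesimal braiding of $H$. Then $\toba(V)$ is a subalgebra of
the graded Hopf algebra $\gr H$ associated to the coradical filtration, and $V=0$
only if $H$ is a group algebra \cite{AS}. So (1) follows from Theorem
\ref{reducible}, since \cite{GG} determines the finite-dimensional pointed Hopf
algebras over $\Sy_5$ with these two infinitesimal braidings.

For (2), recall that $\GK\gr H\le\GK H$ \cite[Lemma 6.5]{KL}. Applying Theorem
\ref{main} to the irreducible summands of $V$, we get $V=V_e$. So no two distinct
group-like elements of $H$ are linked by a non-trivial skew-primitive element. By
\cite{Mo}, $H$ is the direct sum of its link-indecomposable components, and the
component $K$ containing $1$ is a Hopf subalgebra stable under conjugation by
$G(H)$. In our case each component contains a single group-like element. Thus $K$
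is connected and $H=\oplus_{g\in\sn}Kg=K\#\ku\sn$.
\end{proof}

\end{document}
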